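\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Ww}{{\cal W}}
\newcommand{\one}{{\bf 1}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\vspace{.2cm}}

\title{Phase diagram and critical exponent of\\ a disordered quantum spin Hall transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Centrosymmetric periodic tight-binding models in two dimensions are perturbed by independent Cauchy potentials, of arbitrary strength, on one orbital per cell. Spin need not be conserved. Exponential localization is proved outside an explicit and generically finite set of critical energies. At every other energy the $\ZM_2$-index of the random system is given by the Fu-Kane parity count of the periodic one, even where the latter is a metal. The transition between the quantum spin Hall and the trivial insulator is therefore direct. At isotropic critical energies the localization length diverges as $|E-E_c|^{-\frac12+o(1)}$. The results apply to the Bernevig-Hughes-Zhang model and also cover plateau transitions of Chern insulators.
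\end{abstract}

\section{Introduction}

Since the work of Kane and Mele \cite{KM}, planar insulators with odd time reversal symmetry are known to come in two kinds. For periodic systems they are told apart by the edge invariant of Avila, Schulz-Baldes and Villegas-Blas \cite{ASV} or, given a center of inversion, by the parity count of Fu and Kane \cite{FK}. The models of \cite{ASV} were set up with a view to adding disorder. The invariant then survives as a Fredholm index whenever the Fermi level is localized \cite{SB,KK}, and localization must fail somewhere between two phases \cite{FSS}. But localization is available only near spectral edges or at strong disorder. These arguments thus say neither where the transition lies, nor whether it takes place at a single energy, nor how the localization length diverges. The same holds for quantum Hall systems \cite{BES,GKS}. Here all three questions are answered for a class of finite range models with independent impurities.

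\vspace{.2cm}

Our first aim is to locate the transition. The impurities sit on one orbital, and the critical energies are those of Bloch waves vanishing on this orbital. All other energies are localized, at every disorder strength (Theorem~\ref{theo-loc}). The reason is that inversion makes the scattering matrix between the impurities symmetric and independent of spin, although the Hamiltonian has neither property. Such energies are known to be exceptional for trimmed Anderson models at strong disorder \cite{ES}. The closest rigorous result on Hall systems is that of Dorlas, Macris and Pul\'e \cite{DMP} on point impurities in a strong magnetic field. There the Landau levels stay infinitely degenerate and the localization length stays bounded.

\vspace{.2cm}

The second aim is the critical behavior. Theorem~\ref{theo-exp} shows that the localization length exponent exists and equals $\frac12$. The upper bound needs a localization estimate which is uniform up to the critical point. It is proved in the appendix. The Dirichlet energy of a scattering matrix used there, the identity \eqref{eq-step} for closing a channel, and the plan of thinning out channels appear in a recent preprint of OpenAI \cite{OAI}. That preprint claims pure point spectrum for the planar Anderson model with uniform potential, without exponential decay or uniformity in the energy. None of its results is assumed here.

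\vspace{.2cm}

The third aim is to identify the phases. Theorem~\ref{theo-FK} shows that the Fu-Kane formula is exact at all non-critical energies and all disorder strengths, although the disorder breaks inversion and closes every gap. Section~\ref{sec-models} gives the resulting phase diagram of the Bernevig-Hughes-Zhang model with a spin mixing term. We know of no earlier disordered quantum spin Hall model whose phase diagram or critical exponent has been determined rigorously.

\vspace{.2cm}

The form of the disorder is essential. With disorder on all orbitals, numerical studies find a metal between the two insulators \cite{OAN,YNIK}, and we prove nothing about that case. Disorder on one sublattice of a Chern insulator was studied numerically in \cite{CLV}.

\section{Centrosymmetric Hamiltonians with impurities}

Let $H$ be a self-adjoint, translation invariant operator of finite range on $\ell^2(\ZM^2)\otimes\CM^L$, with Bloch matrices $H(k)$. We suppose that there is a unitary involution $I$ of $\CM^L$ with $IH(k)I=H(-k)$. Two cases are treated together.
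\begin{itemize}
\item The unitary case $r=1$: no further symmetry is imposed.
\item The symplectic case $r=2$: there is an anti-unitary $\Theta$ on $\CM^L$ with $\Theta^2=-\one$, $\Theta I=I\Theta$ and $\Theta H(k)\Theta^{-1}=H(-k)$.
\end{itemize}
An {\it even orbital} is an isometry $\Gamma:\CM^r\to\CM^L$ with $I\Gamma=\Gamma$ whose range, for $r=2$, is $\Theta$-invariant. Fix one, and let $v=(v_x)_{x\in\ZM^2}$ be independent with density $\lambda/(\pi(v^2+\lambda^2))$, where $\lambda>0$. The random Hamiltonian and its resolvent are
$$
H_v\;=\;H+v\otimes\Gamma\Gamma^*\;,\qquad G(z)\;=\;(H_v-z)^{-1}\;.
$$
The norm $|x|$ on $\ZM^2$ is the maximum norm.

\subsection{Critical energies}

\begin{defini}
A dark state of energy $E$ is a vector $\psi\neq0$ with $H(k)\psi=E\psi$ for some real $k$ and $\Gamma^*\psi=0$. The compact set of their energies is denoted by $\Cc$.
\end{defini}

At the four momenta in $\{0,\pi\}^2$ the matrix $H(k)$ commutes with $I$, and all its odd eigenvectors are dark.

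\begin{proposi}
For Lebesgue almost every $H$ of a given range $\geq1$ with these symmetries, $\Cc$ is finite. For $r=2$ it then consists of the energies of these odd eigenvectors.
\end{proposi}

\pf Fix $k\notin\{0,\pi\}^2$. Using only a constant term and a term proportional to $\sin k_j$, one can make $H(k)$ any hermitian matrix, which for $r=2$ has to commute with $I\Theta$. Among complex, respectively quaternionic, hermitian matrices, those having an eigenvector in a given hyperplane form a semialgebraic set of codimension $2r$. Since $k$ has two components, almost every $H$ has dark states at finitely many such $k$ if $r=1$, and at none if $r=2$. The same count in the even sector excludes even dark states at $k\in\{0,\pi\}^2$.\qed

\subsection{The scattering matrix of the impurities}

Set $H_\lambda=H-i\lambda\Gamma\Gamma^*$ and $G_\lambda(z)=(H_\lambda-z)^{-1}$. Taking the imaginary part of $\langle\psi|(H_\lambda(k)-E)\psi\rangle$ shows that the eigenvectors of $H_\lambda(k)$ with real eigenvalue are exactly the dark states. Hence $G_\lambda(k,z)$ is analytic near real $k$ if $\Im m\, z>0$ or $z\in\RM\setminus\Cc$. Define
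$$
S(k,z)\;=\;\one+2i\lambda\,\Gamma^*G_\lambda(k,z)\Gamma\;.
$$
Like the edge unitary of \cite{ASV}, this is the Cayley transform of a Green matrix.

\begin{proposi}\label{prop-S}
$S(k,z)$ is a scalar and is even in $k$. It has modulus $1$ for $z\in\RM\setminus\Cc$, and modulus less than $1$ for $\Im m\,z>0$. In the latter case, view $S$ as a convolution on $\ell^2(\ZM^2)$ and let $Z$ be multiplication by the independent uniform phases $\zeta_x=(v_x+i\lambda)/(v_x-i\lambda)$. Then
\begin{equation}\label{eq-G}
G\;=\;G_\lambda+2i\lambda\,G_\lambda\Gamma\,(Z+ZTZ)\,\Gamma^*G_\lambda\;,\qquad T=(\one-SZ)^{-1}S\;.
\end{equation}
\end{proposi}

\pf Evenness follows from $I\Gamma=\Gamma$. For $r=2$, the operator $H_\lambda(k)$ is symmetric for the symplectic form $\langle I\Theta\psi|\phi\rangle$. Hence so is $S(k,z)$ on $\CM^2$, and such a $2\times2$ matrix is scalar. The resolvent identity gives $\one-S^*S=4\lambda\,\Im m(z)\,\Gamma^*G_\lambda^*G_\lambda\Gamma$. Finally
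$$
G=G_\lambda-G_\lambda\Gamma\big[(v+i\lambda)^{-1}+\Gamma^*G_\lambda\Gamma\big]^{-1}\Gamma^*G_\lambda\;,
$$
and the bracket equals $(S-Z^{-1})/(2i\lambda)$.\qed

Replace $Z$ by $tZ$ in \eqref{eq-G}. The right side is analytic for $|t|\leq1$, and the law of $Z$ is rotation invariant. The mean value property and subharmonicity give
\begin{equation}\label{eq-mean}
\EM\,G(z)=G_\lambda(z)\;,\qquad \EM\,\|G(z;0,x)\|^{\frac14}\;\geq\;\|G_\lambda(z;0,x)\|^{\frac14}\;.
\end{equation}
The first identity is Lloyd's \cite{Llo}. It shows that the density of states is positive on $\RM\setminus\Cc$, so $H_v$ has no spectral gap there.

\section{Localization}

\subsection{Non-critical energies}

\begin{theo}\label{theo-loc}
Let $\lambda>0$ and $E\notin\Cc$. There are $C,\ell,\eta_0>0$, locally uniform in $E$ and in $H$ of fixed range, such that
\begin{equation}\label{eq-FM}
\EM\,\|G(E+i\eta;0,x)\|^{\frac14}\;\leq\;C\,e^{-|x|/\ell}\;,\qquad 0<\eta<\eta_0\;.
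\end{equation}
Almost surely the spectrum of $H_v$ in $\RM\setminus\Cc$ is pure point with exponentially decaying eigenfunctions.
\end{theo}

\pf The function $S(\cdot,E)$ is analytic, even and unimodular. Its Fourier coefficients therefore satisfy \eqref{eq-A} for some $A$ and $R$. Theorem~\ref{theo-net} in the appendix bounds $T$ for all nearby $H$ and $z$. As $G_\lambda$ decays exponentially, \eqref{eq-G} gives \eqref{eq-FM}.

By Proposition~\ref{prop-S}, all $\Gamma^*H(k)^n\Gamma$ are scalar. Hence the $r$ subspaces generated under $H$ by the vectors $\delta_x\otimes\Gamma e_a$, $x\in\ZM^2$, are orthogonal for different basis vectors $e_a\in\CM^r$. They reduce $H_v$, and on each of them every $v_x$ is a rank one perturbation. There \eqref{eq-FM} and the Simon-Wolff criterion \cite{SW,AM} give the claim. On the orthogonal complement $H_v=H=H_\lambda$, so the spectrum of this part lies in $\Cc$.\qed

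\subsection{The critical exponent}

The localization length $\xi(E)$ is the infimum of all $\ell$ such that, for some $C$ and all $x$, the upper limit as $\eta\downarrow0$ of the left side of \eqref{eq-FM} is at most $Ce^{-|x|/\ell}$.

Suppose that the dark states of energy $E_c$ form an $r$-dimensional space at a single momentum $k_c$. They are also eigenvectors of $H_\lambda(k_c)^*$, so the eigenvalue $E_c$ is semisimple. It continues to an analytic $r$-fold eigenvalue $\mu(k)$ of $H_\lambda(k)$. For $r=2$ it does not split, by the symplectic symmetry used in Proposition~\ref{prop-S}.

\begin{defini}
Such an $E_c$ is called isotropic if $\mu(k_c+\kappa)=E_c+\alpha\,Q(\kappa)+O(|\kappa|^3)$ with a positive definite real quadratic form $Q$ and $\Im m\,\alpha<0$.
\end{defini}

A rotation symmetry of order at least $3$ which fixes $k_c$ and the orbital forces the quadratic term to be a multiple of such a $Q$.

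\begin{theo}\label{theo-exp}
Let $E_c$ be isotropic and $\lambda>0$. There is $c>0$, and for each $\delta>0$ a constant $C_\delta$, such that for all $E\neq E_c$ near $E_c$
$$
c\,|E-E_c|^{-\frac12}\;\leq\;\xi(E)\;\leq\;C_\delta\,|E-E_c|^{-\frac12-\delta}\;.
$$
\end{theo}

\pf Put $\epsilon=E-E_c$. As $\alpha$ is not real,
$$
|\mu(k_c+\kappa)-E|\;\geq\; c\,(|\epsilon|+|\kappa|^2)
$$
for small complex $\kappa$ with $|\Im m\,\kappa|\leq c|\epsilon|^{1/2}$. Away from $k_c$ the matrix $H_\lambda(k)-E$ is uniformly invertible. So $E\notin\Cc$, and $G_\lambda(\cdot,E)$ is analytic in a strip of width $c|\epsilon|^{1/2}$.

By Rouch\'e's theorem, $\mu(k_c+te_1)=E$ has a solution with $|t|\leq C|\epsilon|^{1/2}$. Hence $G_\lambda(\cdot,E)$ is not analytic in a strip of width $C'|\epsilon|^{1/2}$. Now \eqref{eq-mean} gives the lower bound.

For the upper bound note that $S^r=\det(H_\lambda^*-E)/\det(H_\lambda-E)$ for real $k$. Near $k_c$, therefore, $S$ is a uniformly analytic function times
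$$
\frac{\mu^\#-E}{\mu-E}\;=\;\frac{\overline\alpha}{\alpha}+\frac{(\overline\alpha/\alpha-1)\,\epsilon+O(|\kappa|^3)}{\mu-E}\;,\qquad \mu^\#(k)=\overline{\mu(\overline k)}\;,
$$
where the remainder is analytic and independent of $E$. In the strip this gives
$$
|\nabla S|\;\leq\; C+C|\epsilon|\,(|\epsilon|+|\kappa|^2)^{-3/2}\;.
$$
The square of the right side has an integral over $\Re e\,\kappa$ which is bounded uniformly in $\epsilon$. By Parseval's identity, \eqref{eq-A} holds with $R=C|\epsilon|^{-1/2}$ and with $A$ {\it independent of} $\epsilon$. Theorem~\ref{theo-net} and \eqref{eq-G} then yield $\xi(E)\leq CR^{1/(1-\delta)}$ for every $\delta\in(0,1)$.\qed

The exponent lies below the Harris bound $1$ of \cite{CCFS}. There is no conflict, because a change of $E$ cannot be absorbed into the law of $v$.

\section{Invariants of the localized phases}

\subsection{The index and its homotopy invariance}

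Let $E\notin\Cc$ and $P=\chi(H_v<E)$. By \eqref{eq-FM}, $E$ is almost surely not an eigenvalue. Write $P$ as an integral of $G(E+i\eta)$ over $\eta$. Use \eqref{eq-FM} and $\|G\|\leq|\eta|^{-1}$ for small $|\eta|$, and the Combes-Thomas estimate otherwise. As in \cite{AG} this gives
\begin{equation}\label{eq-P}
\EM\,\|P(0,x)\|\;\leq\;Ce^{-c|x|}\;,
\end{equation}
locally uniformly in $H$. Let $U$ be multiplication by $e^{i\arg(x_1+ix_2)}$. Then $K=UPU^*-P$ is almost surely compact, and one sets
$$
\nu(E)=\begin{cases}\dim\ker(K-\one)-\dim\ker(K+\one)\;,&r=1\;,\\ \dim\ker(K-\one)\bmod2\;,&r=2\;.\end{cases}
$$
This number is almost surely constant \cite{BES,AG,SB,KK}. For a periodic operator with a gap at $E$ it is the Chern number up to sign, respectively the Kane-Mele index \cite{BES,FSS}.

\begin{proposi}\label{prop-hom}
$\nu(E)$ is constant along any continuous path of pairs $(H,\Gamma)$ as above, of bounded range, without dark states of energy $E$.
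\end{proposi}

\pf After an on-site change of basis, $\Gamma$ is fixed. As $t\to t_0$, almost surely $P_t\to P_{t_0}$ strongly. Decomposing $K_t-K_{t_0}$ into diagonals bounds the mean of its third Schatten norm by
$$
C\sum_{b}\Big(\sum_x\min\Big(1,\frac{|b|}{1+|x|}\Big)^3\;\EM\,\|(P_t-P_{t_0})(0,b)\|^3\Big)^{\frac13}\;.
$$
This tends to zero by \eqref{eq-P} and dominated convergence. For $0<a<1$ the eigenvalues $\pm a$ of $K$ have equal multiplicity \cite{ASS}, which is even if $r=2$ \cite{KK}. So $\nu$ can be computed by counting all eigenvalues of modulus above a level which is not an eigenvalue, and this count is stable under small changes of $K$. Thus $\nu_t\to\nu_{t_0}$ in probability, and these numbers are not random.\qed

\subsection{The parity formula}

Let $n(E)$ be the total multiplicity of the eigenvalues below $E$ of the four matrices $H(k)$, $k\in\{0,\pi\}^2$, in the odd sector $I=-1$, divided by $r$. For periodic operators with a gap at $E$, the Kane-Mele index \cite{FK} and the Chern number \cite{HPB} equal $n(E)$ modulo $2$.

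\begin{theo}\label{theo-FK}
For every $\lambda>0$ and every $E\notin\Cc$, one has $\nu(E)=n(E)\bmod 2$.
\end{theo}

\pf Let $E=0$. We deform the model, without creating dark states of energy $0$, into a gapped periodic one plus decoupled impurities. The odd sector at $k\in\{0,\pi\}^2$ is never changed.

{\it Step 1: moving the impurity along a chain.} Add two even orbitals, coupled only to each other, with eigenvalues $\pm1$. This does not affect $\nu$. For a Bloch vector let $\psi\in\CM^L$ be its old part, $u_0=\Gamma^*\psi$, and let $u_1,u_2\in\CM^r$ be the new amplitudes. For $\theta\in[0,\frac\pi2]$ couple $u_1$ to the combination $u_2-\sin\theta\,u_0$, and put the impurity on $\cos\theta\,u_0+\sin\theta\,u_2$.

In a dark state of energy $0$ both combinations vanish, so $u_0=u_2=0$. The equation at $u_2$ gives $u_1=0$, and $\psi$ would be an old dark state. Hence the path is allowed. Repeating it $m$ times and adjusting signs, we obtain a chain $u_0,\dots,u_{2m}$ with hopping $-1$ and the impurity at $u_{2m}$.

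{\it Step 2: opening a gap.} Switch on terms $t_j(k)$ acting on $u_j$ for $0\leq j<2m$, where the $t_j$ are real even trigonometric polynomials. Put $u_{-1}=t_0u_0-u_1$. The equations at energy $0$, except the one at $u_{2m}$, become
\begin{equation}\label{eq-chain}
H(k)\psi=-\Gamma u_{-1}\;,\qquad \binom{u_{j+1}}{u_j}=M(t_j)\binom{u_j}{u_{j-1}}\;,\qquad M(t)=\begin{pmatrix}t&-1\\1&0\end{pmatrix}.
\end{equation}
The first one gives
$$
\psi=-G_\lambda\Gamma(u_{-1}+i\lambda u_0)\;,\qquad S\,(u_{-1}+i\lambda u_0)=u_{-1}-i\lambda u_0\;.
$$
A dark state has $u_{2m}=0$, and $u_{2m-1}=0$ by the remaining equation. So it vanishes identically, whatever the $t_j$ are.

Being even, $S(\cdot,0)$ has no winding. Thus $S=e^{-2i\vartheta}$ with $\vartheta$ continuous, periodic and even. Every non-zero solution of \eqref{eq-chain} then has $(u_0,u_{-1})=(\lambda^{-1}\sin\vartheta,\cos\vartheta)\,c$ with $0\neq c\in\CM^r$. The rotation which turns this real vector to the first axis has a continuous, periodic and even angle. It is a product of small rotations, each of which is a product of three shears:
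$$
\begin{pmatrix}\cos\varphi&-\sin\varphi\\ \sin\varphi&\cos\varphi\end{pmatrix}
=\begin{pmatrix}1&-\tan\frac\varphi2\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\ \sin\varphi&1\end{pmatrix}
\begin{pmatrix}1&-\tan\frac\varphi2\\0&1\end{pmatrix}.
$$
The upper and lower shears are exactly the matrices $-M(t)M(0)$ and $-M(0)M(t)$. Hence $m$ and continuous even $t_j$ can be chosen such that $u_{2m}\neq0$ for every non-zero solution and every $k$. This persists when the $t_j$ are approximated by even trigonometric polynomials. It means that the periodic operator $H'$ obtained by deleting the orbital $u_{2m}$ is invertible.

{\it Step 3: decoupling.} Switch off the last bond. A dark state along this path would lie in the kernel of some $H'(k)$, so there is none. At the end $P$ is the direct sum of the Fermi projection of $H'$ and an on-site projection. Proposition~\ref{prop-hom} and the periodic formula for $H'$ conclude the proof.\qed

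\section{The Bernevig-Hughes-Zhang model}\label{sec-models}

Let $\sigma_j$ be the Pauli matrices, $k_3=k_2-k_1$ and $m,g\in\RM$. Consider
$$
H(k)=\begin{pmatrix}M(k)&F(k)\\F(k)^*&-M(k)\end{pmatrix},\qquad
\begin{aligned}M&=m+2-\cos k_1-\cos k_2+g^2(1-\cos k_3)\;,\\ F&=\sin k_1\,\sigma_3-i\sin k_2+g\sin k_3\,\sigma_1\;.\end{aligned}
$$
Take $I={\rm diag}(1,-1)$, let $\Theta$ be $i\sigma_2$ times complex conjugation, and put the impurities on the upper orbital. This operator belongs to the class studied in \cite{ASV}. For $g=0$ it is the model of \cite{BHZ}. For $g\neq0$ the $H(k)$ generate all $4\times4$ matrices, so no spin component is conserved.

Since $F^*F=\sin^2k_1+\sin^2k_2+g^2\sin^2k_3$, dark states occur only for $k\in\{0,\pi\}^2$. Their energies are
$$
-m\;,\qquad -m-4\;,\qquad -m-2-2g^2\ \ \mbox{(twice)}\;.
$$
Near $k=0$, the equation $(M-i\lambda-\mu)(M+\mu)+F^*F=0$ gives
$$
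\mu(k)=-m-\Big(\frac12+\frac1{2m-i\lambda}\Big)\big(k_1^2+k_2^2+g^2k_3^2\big)+O(|k|^4)\;.
$$
So $E_c=-m$ is isotropic. For all $m$, $g$ and $\lambda>0$, Theorems~\ref{theo-loc}--\ref{theo-FK} now state the following.
\begin{itemize}
\item The spectrum is $\RM$ and is pure point. Exponential localization holds at all but at most three energies.
\item At non-critical $E$ the system is a quantum spin Hall insulator if $-m-4<E<-m$, and is trivial otherwise.
\item The transition at $E=-m$ has the exponent $\frac12$.
\end{itemize}
In particular, arbitrarily weak disorder creates a quantum spin Hall phase in the valence band of the trivial insulator $m>0$.

One spin block at $g=0$ is the Chern insulator of Qi, Wu and Zhang \cite{QWZ}. The same statements hold for it, with odd Chern number in place of the non-trivial $\ZM_2$-index.

\appendix
\section{Symmetric networks with random phases}

Let $S_0$ be a unitary convolution on $\ell^2(\ZM^2)$ whose kernel $s$ is even and satisfies, with $A,R\geq1$,
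\begin{equation}\label{eq-A}
\sum_x|x|^2\,|s(x)|^2\,e^{|x|/R}\;\leq\;A\;.
\end{equation}
Let $Z$ be multiplication by independent uniform phases $\zeta_x$.

\begin{theo}\label{theo-net}
For every $A$ and $\delta\in(0,1)$ there is $\ell_0$ with the following property. If $\ell\geq\ell_0$ and $R\leq\ell^{1-\delta}$, there are a constant $C$ and a neighborhood of $S_0$ for the norm $\sup_x|s(x)|e^{|x|/4R}$ such that, for all convolutions $S$ in it with $\|S\|<1$,
$$
\EM\,|T(0,y)|^{\frac14}\;\leq\;Ce^{-|y|/\ell}\;,\qquad T=(\one-SZ)^{-1}S\;.
$$
\end{theo}

We argue along {\it admissible sequences} of triples $(S_0,R,\ell)$. This means that $A$ is fixed, $\ell\to\infty$ and $\limsup\log R/\log\ell<1$. The symbol $o(1)$ refers to such a sequence, and constants $C$ depend only on $A$ until the very end. A random quantity is {\it negligible} if its $L^2$-norm is $O(\ell^{-a})$ for every $a$. Put $w=\sqrt{R\ell}$. Then $w=o(\ell)$, and $\sum_{|x|\geq w}|s(x)|$ is negligible. Let $B_t=\{|x|<t\}$.

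\subsection{Closing channels}

Let $S$ be a symmetric unitary on $\ell^2(\ZM^2)$. Set $p_{xy}=|S_{xy}|^2$ and $\tau_z=1-p_{zz}$, and call $z$ {\it open} if $\tau_z>0$. A {\it move} at an open site $z$ with parameter $|\zeta|\leq1$ replaces $S$ by
$$
S'_{xy}=S_{xy}+\gamma S_{xz}S_{zy}\;,\qquad S'_{xz}=S'_{zx}=\frac{\sqrt{1-|\zeta|^2}}{1-\zeta S_{zz}}\,S_{xz}\;,\qquad S'_{zz}=\frac{S_{zz}-\overline\zeta}{1-\zeta S_{zz}}\;,
$$
where $x,y\neq z$ and $\gamma=\zeta/(1-\zeta S_{zz})$. On the graph $b=Sa$ this is the substitution
$$
(a_z,b_z)\;\mapsto\;(1-|\zeta|^2)^{-\frac12}\,(a_z-\zeta b_z\,,\,b_z-\overline\zeta a_z)\;.
$$
For $|\zeta|=1$ it imposes $a_z=\zeta b_z$ and {\it closes} $z$. Hence $S'$ is a symmetric unitary, and moves at different sites commute. Closing a finite set $D$ in $S_0$ with the phases $\zeta_x$ gives an operator $S_D$, which on $D^c$ agrees with $(\one-S_0Z\one_D)^{-1}S_0$.

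The parameter $\zeta$ will always be the exit point of a Brownian motion started at $0$ from a subdomain of the unit disc. For closing we use the whole disc. Site and domain may depend on the past. Thus $\EM\,\zeta^n=\EM\,\gamma=0$ for $n\geq1$.

{\it Suppose each site of $D$ is moved at most once and the remaining open sites of $D$ are then closed. The result on $D^c$ has the law of $S_D$.} Indeed, a move with $\zeta$ followed by closing with $\zeta'$ amounts to closing with $(\zeta+\zeta')/(1+\overline\zeta\zeta')$. The $n$th power of this phase has conditional mean $\zeta^n$. By successive conditioning, all non-trivial monomials in the resulting phases have mean zero.

One has $p'_{xz}=p_{xz}(1+2\Re e(\gamma S_{zz})-\tau_z|\gamma|^2)$. With $\theta=\tau_z\EM|\gamma|^2\in[0,1]$, which equals $1$ for closing, it follows that
\begin{equation}\label{eq-star}
\EM\,p'_{xy}=p_{xy}+\theta\,\frac{p_{xz}p_{zy}}{\tau_z}\;,\qquad \EM\,p'_{xz}=(1-\theta)\,p_{xz}\;.
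\end{equation}
In particular every $\tau_x$ is a supermartingale.

For a real function $f$ which is constant outside a finite set, define
$$
m_x=\sum_yp_{xy}(f_y-f_x)\;,\qquad e_x=\sum_yp_{xy}(f_y-f_x)^2\;,\qquad \Ee(f)=\frac12\sum_xe_x\;.
$$
For complex $f$ the energies of the real and imaginary parts are added. Under a move,
\begin{equation}\label{eq-step}
\Ee'(f)\;=\;\Ee(f)-2\Re e(\gamma\beta)-|\gamma|^2m_z^2\;,\qquad |\beta|\leq e_z\;.
\end{equation}
To see this, normalize $f_z=0$. By $\sum_{y\neq z}\overline{S_{xy}}S_{zy}=-\overline{S_{xz}}S_{zz}$, the pairs $x,y\neq z$ contribute
$$
-2\Re e\big(\gamma(S_{zz}e_z+\beta)\big)+|\gamma|^2(\tau_ze_z-m_z^2)\;,\qquad \beta=\sum_{x,y}\overline{S_{xy}}\,S_{xz}f_x\,S_{zy}f_y\;.
$$
The pairs containing $z$ contribute $e_z(2\Re e(\gamma S_{zz})-\tau_z|\gamma|^2)$. Thus every $\Ee(f)$ is a supermartingale, and a move loses $\theta m_z^2/\tau_z$ in the mean.

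\begin{lemma}\label{lem-local}
Let $D\subset B_{4\ell}$.

{\rm (i)} If $S$ arises from $S_0$ by moves in $D$, then $\sum_{{\rm dist}(x,D)>w}\|(S-S_0)\delta_x\|$ is negligible.

{\rm (ii)} Let $D$ be a union of sets $D_j$ at mutual distances $>2w$. If $x\notin D_j$ is within distance $w$ of $D_j$, then $\|(S_D-S_{D_j})\delta_x\|$ is negligible.
\end{lemma}

\pf Let $S'$ arise from any $S$ by moves in a finite set $F$. Then $\EM\,S'_{xy}=S_{xy}$ for $x,y\notin F$. Hence for $x\notin F$
$$
\EM\,\|(S'-S)\delta_x\|^2\;=\;2-2\,\Re e\,\langle S\delta_x|\EM\,S'\delta_x\rangle\;\leq\;4\,\|\one_FS\delta_x\|\;.
$$
This gives (i). For (ii) take $S=S_{D_j}$ and $F=D\setminus D_j$, and estimate $\|\one_FS\delta_x\|$ by (i) and the symmetry of $S$.\qed

Consequently, for bounded $f$ and up to negligible errors, the change of $\Ee(f)$ on closing $D$ is the sum of its changes on closing each $D_j$ alone. The $j$th change depends only on $f$ within distance $w$ of $D_j$.

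\begin{lemma}\label{lem-thin}
Let $|f|\leq C$ and let $\Lambda$ be finite. Starting from any $S$ with energy $\Ee_0$, close the open sites of $\Lambda$ one by one, always choosing a site with minimal $e_z/\tau_z$. Let $\Ww=\sum_{x\in\Lambda}\tau_x$ be the current weight and $\Ee^*$ the largest energy that occurs. Then, for $b\geq1$,
$$
\EM\,(1+\Ee^*)^2\leq C(1+\Ee_0)^2\;,\qquad \EM\sum_{{\rm steps\ with\ }\Ww\geq b}\frac{e_z^2}{\tau_z}\;\leq\;C(1+\Ee_0)^{\frac32}\,b^{-\frac12}\;.
$$
\end{lemma}

\pf The chosen site has $e_z/\tau_z\leq\min(C,2\Ee/\Ww)$. Hence
$$
e_z^2/\tau_z\;\leq\; C(1+\Ee^*)^{\frac32}\,\tau_z\max(\Ww,1)^{-\frac32}\;.
$$
Let $u_b$ be the concave function with $u_b(0)=0$ and $u_b'(t)=\max(t,b)^{-3/2}$. It is bounded by $3b^{-1/2}$. Since $\EM\,\Ww'\leq\Ww-\tau_z$, each step lowers $u_b(\Ww)$ by at least $\tau_zu_b'(\Ww)$ in the mean.

So every tail of the sum $N_b=\sum_{\rm steps}\tau_zu_b'(\Ww)$ has conditional mean at most $3b^{-1/2}$. Expanding the fourth power gives $\EM N_b^4\leq4!\,(3b^{-1/2})^4$. By \eqref{eq-step} and the inequalities of Doob and H\"older,
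$$
\EM(1+\Ee^*)^2\leq C(1+\Ee_0)^2+C\,\EM\sum\frac{e_z^2}{\tau_z}\leq C(1+\Ee_0)^2+C\big(\EM(1+\Ee^*)^2\big)^{\frac34}\;.
$$
The left side is finite because $\Lambda$ is. This proves the first bound. H\"older's inequality with $N_b$ proves the second.\qed

\subsection{Closing loses energy}

Put $W=S^*fS-f$. Then $\|W\delta_x\|^2=e_x$ and $W_{xx}=m_x$. The next lemma shows that finitely many sites cannot carry energy among themselves without some of it being lost.

\begin{lemma}\label{lem-rigid}
Let $|f|\leq C$, let $\Aa$ be a set of $n$ sites, and let $\Delta$ be the mean loss of $\Ee(f)$ on closing $\Aa$. Then
$$
\sum_{y,z\in\Aa}|W_{yz}|^2\;\leq\;Cn^3\sqrt\Delta+\sum_{y\in\Aa,\;x\notin\Aa}p_{xy}(f_x-f_y)^2\;.
$$
\end{lemma}

\pf Let $x\in\Aa$, and let $B\subset\Aa\setminus\{x\}$ have at most two elements. Close $B$ first and $x$ next. By \eqref{eq-step}, the value $m_x'$ after closing $B$ satisfies $\EM\,m_x'^2\leq\Delta$. Hence all Fourier coefficients of $|d|^2m_x'$ are at most $16\sqrt\Delta$ in modulus, where $d=\det(\one-\one_BSZ\one_B)$.

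For $B=\{y,z\}$, the new column at $x$ multiplied by $d$ is, outside $B$,
$$
S\delta_x+\zeta_y\,S(S_{yx}\delta_y-S_{yy}\delta_x)+\zeta_z\,S(S_{zx}\delta_z-S_{zz}\delta_x)+\zeta_y\zeta_z\,\phi
$$
with some vector $\phi$. The coefficient vector of $\zeta_y$ vanishes at $y$, and that of $\zeta_z$ vanishes at $z$. Therefore the coefficient of $\overline{\zeta_y}\zeta_z$ in $|d|^2m_x'$ is
$$
\overline{S_{yx}}S_{zx}W_{yz}-\overline{S_{yx}}S_{zz}W_{yx}-\overline{S_{yy}}S_{zx}W_{xz}+\overline{S_{yy}}S_{zz}W_{xx}\;.
$$
In the same way, for $B=\{y\}$ the coefficient of $\zeta_y$ is $S_{yx}W_{xy}-S_{yy}W_{xx}$. For $B=\emptyset$ one gets $W_{xx}$. Successively,
$$
|W_{xx}|\;,\quad|S_{xy}W_{xy}|\;,\quad|S_{xy}S_{xz}W_{yz}|\;\;\leq\;C\sqrt\Delta
$$
for distinct $x,y,z\in\Aa$.

Now multiply $W_{yz}=\sum_x\overline{S_{xy}}(f_x-f_y)S_{xz}$ by $\overline{W_{yz}}$. The terms with $x\in\Aa$ are covered by these bounds. Thus $|W_{yz}|^2\leq Cn\sqrt\Delta+|W_{yz}||\rho_{yz}|$, where $\rho_{yz}$ is the sum over $x\notin\Aa$. By unitarity $\sum_z|\rho_{yz}|^2\leq\sum_{x\notin\Aa}p_{xy}(f_x-f_y)^2$, and the claim follows.\qed

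Fix a compactly supported Lipschitz function $\varphi$ equal to $x_1$ on $[-1,2]^2$. Let $f(x)=\varphi(x/\ell)$ and $\Lambda=[0,\ell)^2\cap\ZM^2$. In dimension two, $\Ee(f)\leq C$ for $S_0$. Put $\sigma=\frac12\sum_xx_1^2|s(x)|^2\leq A$ and
$$
\varepsilon(S_0,\ell)\;=\;\sigma-\big(\mbox{mean loss of }\Ee(f)\mbox{ on closing }\Lambda\big)\;.
$$
Let $N$ be the set of sites outside $\Lambda$ within distance $2w$ of it. For $S_0$ one has $\sum_{x\in\Lambda\cup N}e_x=2\sigma+o(1)$. By Lemma~\ref{lem-local}(i), moves in $\Lambda$ change the other $e_x$ only negligibly. So after any of the procedures above,
\begin{equation}\label{eq-near}
\EM\sum_{x\in\Lambda\cup N}e_x\;\geq\;2\,\varepsilon(S_0,\ell)+o(1)\;,
\end{equation}
with equality once $\Lambda$ is closed. In particular $\varepsilon\geq-o(1)$.

\begin{proposi}\label{prop-zero}
$\varepsilon(S_0,\ell)\to0$ along every admissible sequence.
\end{proposi}

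\pf Let $\varepsilon_*\leq A$ be the supremum of $\limsup\varepsilon$ over all admissible sequences, and suppose $\varepsilon_*>0$. Fix parameters $q,K,n_0\geq1$, $b\geq q^4$, $\alpha\leq\frac14$ and $\eta\leq\varepsilon_*/3$. Take a sequence with $\varepsilon\geq\varepsilon_*-\eta$. The energy of long links is measured by
$$
\Psi\;=\;\Ee(f)-\Ee(g)\;=\;\frac12\sum_{x,y}p_{xy}\,\psi(f_x-f_y)\;,\qquad g=\frac{e^{iqf}}q\;,
$$
where $\psi(t)=t^2-2q^{-2}(1-\cos qt)$ satisfies $0\leq\psi(t)\leq q^2t^4$. We make moves in three stages.

{\it Stage 1.} Close $K^2$ squares in $\Lambda$ of side $\ell_1=\ell/K-3w$, at mutual distances $>2w$. By Lemma~\ref{lem-local} the mean loss is $\sigma-\varepsilon(S_0,\ell_1)+o(1)\geq\sigma-\varepsilon_*+o(1)$. Hence {\it all later moves in $\Lambda$ together lose at most $\eta+o(1)$.}

Lemma~\ref{lem-thin}, applied in each square, bounds its contribution to $\Ee(f)$ by $CK^{-2}+o(1)$ in $L^2$. So now $\EM\,\Ee(f)^2\leq C$. Links longer than $2\ell/K$ are negligible by Lemma~\ref{lem-local}. Therefore $\EM\,\Psi\leq Cq^2K^{-2}+o(1)$.

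{\it Stage 2.} Run the procedure of Lemma~\ref{lem-thin} until $\Ww<b$. Still $\EM\,\Ee(f)^2\leq C$. One has $|m_z(g)|\leq|m_z|+qe_z/2$. By \eqref{eq-step}, a step raises $\EM\,\Psi$ by at most $(q|m_z|e_z+q^2e_z^2)/\tau_z$. Also $\EM\sum m_z^2/\tau_z\leq C$, since this is a loss of energy. The Cauchy-Schwarz inequality and Lemma~\ref{lem-thin} bound the total increase by $Cqb^{-1/4}$.

{\it Stage 3.} The weight is now bounded, but the number of open sites is not. Visit them once in a fixed order. If $0<\tau_z<\alpha$, stop the Brownian motion when $\tau_z'$ reaches $0$ or $\alpha$. Otherwise do nothing.

As $\log(1-\tau_z')$ is harmonic in $\zeta$, the site stays open with probability $\log(1-\tau_z)/\log(1-\alpha)$. This lies between $(1-\alpha)\tau_z/\alpha$ and $\tau_z/\alpha$. Hence $\theta\leq\alpha$. Moreover, the number $n$ of open sites of $\Lambda$ at the end satisfies $\EM\,n\leq b/\alpha$.

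By \eqref{eq-star}, a move at $z$ raises the sum of $e_x$ over the sites not yet visited by at most $2\alpha e_z$ in the mean. The values $e_z$ at the times of the visits therefore satisfy
$$
(1-2\alpha)\,\EM\sum e_z\;\leq\;2\,\EM\,\Ee(f)\;\leq\; C\;.
$$
Since $|m_z(g)|^2\leq\tau_ze_z\leq C\tau_z^2$, this stage raises $\EM\,\Psi$ by at most $C\alpha$. Since $e_z^2/\tau_z\leq Ce_z$, it also keeps $\EM\,\Ee(f)^2\leq C$ by \eqref{eq-step}. Altogether
\begin{equation}\label{eq-Psi}
\EM\,\Psi\;\leq\;C\big(q^2K^{-2}+qb^{-\frac14}+\alpha\big)+o(1)\;.
\end{equation}

{\it The boundary layer.} Let $0\leq\chi\leq1$ equal $1$ on $N$, have Lipschitz constant $q/\ell$, and vanish at distance $\ell/q$ from $N$. Put $h=\chi g$. For $S_0$ one has $\Ee(h)\leq C/q+o(1)$, and this bound persists in the mean. For $x\in N$ and $t=f_x-f_y$ we have $|h_x-h_y|\geq|\sin qt|/q$. Also $t^2\leq C(q^{-2}\sin^2qt+\psi(t))$. So $e_N=\sum_{x\in N}e_x$ satisfies
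\begin{equation}\label{eq-layer}
\EM\,e_N\;\leq\;C/q+C\,\EM\,\Psi+o(1)\;.
\end{equation}

{\it Conclusion.} Let $\Aa$ be the set of open sites of $\Lambda$. The other sites of $\Lambda$ are decoupled. By Lemma~\ref{lem-local}(i), the entries of $S$ and $W$ between $\Lambda$ and $(\Lambda\cup N)^c$ are negligible in Hilbert-Schmidt norm. Up to negligible terms, therefore,
$$
\sum_{y\in\Aa}e_y\;=\;\sum_{y\in\Aa}\|W\delta_y\|^2\;\leq\;\sum_{y,z\in\Aa}|W_{yz}|^2+e_N\;\leq\;Cn^3\sqrt\Delta+2e_N\;,
$$
where Lemma~\ref{lem-rigid} was used. By Stage 1, $\EM\,\Delta\leq\eta+o(1)$. Use this bound when $n\leq n_0$, and use $\EM\,\Ee(f)^2\leq C$ when $n>n_0$. Then \eqref{eq-near}--\eqref{eq-layer} give
$$
\varepsilon_*\;\leq\;C\Big(q^{-1}+q^2K^{-2}+qb^{-\frac14}+\alpha+\big(b/\alpha n_0\big)^{\frac12}+n_0^3\,\eta^{\frac12}\Big)\;.
$$
Choosing first $q$, then $K$, $b$ and $\alpha$, then $n_0$ and finally $\eta$ leads to a contradiction.\qed

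\subsection{Decay of the resolvent}

For a contraction $Y$, a Hilbert-Schmidt operator $X$ and a vector $b$,
\begin{equation}\label{eq-Kol}
\EM\,\|X(\one-YZ)^{-1}b\|^{\frac12}\;\leq\;C\,\|X\|_{\HS}^{\frac12}\,\|b\|^{\frac12}\;.
\end{equation}
Bounds of this kind go back to \cite{AENSS}. To prove it, average over a common phase of $Z$. By unitary dilation, $t\mapsto\langle a|(\one-tYZ)^{-1}b\rangle$ is the Cauchy transform of a measure of mass at most $\|a\|\|b\|$. Kolmogorov's inequality gives \eqref{eq-Kol} for $X$ of rank one. Averaging over $a=X^*g$ with Gaussian $g$ gives the general case.

\begin{proposi}\label{prop-power}
Let $V_\ell=\|\one_{B_\ell^c}\,S_{B_\ell\setminus\{0\}}\,\delta_0\|$. Along every admissible sequence, $\EM\,V_\ell^{1/2}=O(\ell^{-a})$ for all $a$.
\end{proposi}

\pf We first show that the transmission through an annulus is small:
\begin{equation}\label{eq-ann}
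\EM\,\|\one_{B_{2\ell}^c}\,S_{B_{2\ell}\setminus B_\ell}\,\one_{B_\ell}\|_{\HS}^2\;=\;o(1)\;.
\end{equation}
The left side is at most the mean energy of $f=\min(1,\max(0,2-|x|/\ell))$ after closing the annulus. This $f$ is an affine function of one coordinate on each of four trapezoids. Fill these with separated squares of side $\ell/K-3w$, leaving out an area $O(\ell^2/K)$. By Lemma~\ref{lem-local} and Proposition~\ref{prop-zero}, applied for either coordinate, closing the squares removes all of the energy except $C/K+o(1)$. Further closing does not increase it in the mean. As $K$ is arbitrary, \eqref{eq-ann} follows.

Now let $D_1=B_\ell\setminus\{0\}$, $F=B_{2\ell}\setminus B_\ell$, $D_2=B_{4\ell}\setminus B_{2\ell}$ and $O=B_{4\ell}^c$. With $S=S_{D_1\cup D_2}$, closing $F$ gives
$$
V_{4\ell}\;=\;\big\|\one_OS\delta_0+\one_OS\one_F\,Z(\one-\one_FS\one_FZ)^{-1}\,\one_FS\delta_0\big\|\;.
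$$
Apply \eqref{eq-Kol} to the phases in $F$. By Lemma~\ref{lem-local}, $\one_OS\delta_0$ is negligible. Up to negligible errors, $\one_FS\delta_0$ and $\one_OS\one_F$ can be replaced by $\one_FS_{D_1}\delta_0$ and $\one_OS_{D_2}\one_F$, which are independent. With \eqref{eq-ann},
$$
\EM\,V_{4\ell}^{\frac12}\;\leq\;o(1)\;\EM\,V_\ell^{\frac12}+O(\ell^{-a})\;.
$$
If $R\leq\ell^{1-\delta}$, this holds uniformly at all scales between $\ell^{1-\delta/2}$ and $\ell$, because any choice of such scales is again admissible. Iterating over these $c\log\ell$ scales and using $V\leq1$ proves the claim.\qed

\noindent{\bf Proof of Theorem~\ref{theo-net}.} For $\|S\|<1$ and $D\subset\ZM^2$ put $T_D=(\one-SZ\one_D)^{-1}S$. It depends only on the phases in $D$, and for $F$ disjoint from $D$
\begin{equation}\label{eq-res}
T_{D\cup F}\;=\;T_D+T_DZ\one_FT_{D\cup F}\;.
\end{equation}
The compression of $T_D$ to $D^c$ is a contraction. Indeed, if $a$ is supported in $D^c$, then $b=T_Da$ solves $b=S(a+Z\one_Db)$, so $\|b\|^2\leq\|a\|^2+\|\one_Db\|^2$.

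By \eqref{eq-Kol} and \eqref{eq-res} with $F=\{x,y\}$, the moments $\EM|T_D(x,y)|^{1/2}$ are bounded uniformly in $D$, $x$ and $y$. Let $\Lambda=B_\ell$ and
$$
t(y)=\EM\,|T(0,y)|^{\frac14}\;,\qquad a(u)=\big(\EM\,|T_{\Lambda\setminus\{0\}}(0,u)|^{\frac12}\big)^{\frac12}\;.
$$
Averaging over $\zeta_0$ gives $\EM|T_\Lambda(0,u)|^{1/2}\leq Ca(u)^2$. By \eqref{eq-res},
$$
T(0,y)\;=\;T_\Lambda(0,y)+\sum_{u\notin\Lambda}T_\Lambda(0,u)\,\zeta_u\,T(u,y)\;.
$$
For given $u$ let $F=\Lambda\cup\{u\}$. Then $\one_FT\delta_y=(\one-YZ)^{-1}b$, with $Y=\one_FT_{F^c}\one_F$ and $b=\one_FT_{F^c}\delta_y$. Both are independent of the phases in $F$, and $\|b\|\leq2\|\one_FT\delta_y\|$. The Cauchy-Schwarz inequality and \eqref{eq-Kol} for the phases in $F$ give, for $y\notin\Lambda$,
$$
t(y)\;\leq\;Ca(y)+C\sum_{u\notin\Lambda}a(u)\sum_{x\in\Lambda\cup\{u\}}t(y-x)\;.
$$
Multiply by $\min(e^{|y|/\ell},M)$, take the supremum over $y$ and let $M\to\infty$. As $t$ is bounded, this proves the theorem provided that
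\begin{equation}\label{eq-crit}
C\,\ell^2\sum_{u\notin\Lambda}a(u)\,e^{|u|/\ell}\;<\;\tfrac12\;.
\end{equation}

The identity $T_D=S+T_DZ\one_DS$ gives $a(u)\leq C\ell\,e^{-(|u|-\ell)/16R}$ for all $S$ near $S_0$. So the terms with $|u|\geq2\ell$ are negligible. The finitely many other terms are continuous at $S=S_0$ by bounded convergence. At $S_0$ they are $O(\ell^{-a})$ for all $a$, by Proposition~\ref{prop-power} and symmetry. Hence \eqref{eq-crit} holds near $S_0$, eventually along every admissible sequence. This gives the existence of $\ell_0$.\qed

\end{document}
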